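\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\title{Topological Orbit Equivalence without Minimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In $1995$ Giordano, Putnam, and Skau showed that invariant probability measures classify minimal Cantor systems up to orbit equivalence. We treat aperiodic systems which need not be minimal, using the invariant Radon measures on open invariant sets. These measures classify all aperiodic systems up to orbit equivalence off a set that is null for each of them. They classify up to exact orbit equivalence whenever the recurrent points form an $F_\sigma$ set. This includes all aperiodic systems of finite rank and all those which are unions of minimal sets. We also prove that every aperiodic Cantor system is orbit equivalent to an AF relation.
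\end{abstract}
\maketitle

\section{Introduction}
This paper carries the orbit equivalence theory of Cantor systems from minimal homeomorphisms to aperiodic ones. Two systems are \emph{orbit equivalent} if some homeomorphism takes the orbits of the first onto the orbits of the second. In the minimal case the situation is completely understood.

\begin{theorem}\cite[Theorem 2.2]{GPS}\label{GPS}
Two minimal Cantor systems are orbit equivalent if and only if some homeomorphism takes the invariant probability measures of one onto those of the other.
\end{theorem}

Theorem~\ref{GPS} has received several new proofs \cite{HKY,MR,Putnam2} and has been extended to minimal $\Z^d$-actions \cite{GMPS2}. Much less is known without minimality. The theorem then fails as stated, even for uniquely ergodic systems, and the problem of understanding orbit equivalence of aperiodic systems is pointed out in \cite{BKMS} and in the survey \cite{BK}. Medynets \cite{Med2} showed that the full group remains a complete invariant. The closest classification known to us is that of Matui \cite{Matui1} for minimal homeomorphisms of the locally compact Cantor set.

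Our invariant is the set $\M(X,T)$ of all invariant Radon measures $\mu$, finite or infinite, each defined on an open invariant set $W_\mu\subseteq X$. Call a Borel set $D$ \emph{thin} if $\mu(D\cap W_\mu)=0$ for all such $\mu$. Call a point $x$ \emph{recurrent} if it is not isolated in its orbit $\cO_T(x)$.

\begin{main}
Let $(X_1,T_1)$ and $(X_2,T_2)$ be aperiodic Cantor systems, and consider the following statements.
\begin{enumerate}
\item The two systems are orbit equivalent.
\item There is a homeomorphism $F:X_1\to X_2$ such that both the set
$D=\{x:F(\cO_{T_1}(x))\ne\cO_{T_2}(Fx)\}$ and its image $F(D)$ are thin.
\item There is a homeomorphism $F:X_1\to X_2$ with $F_*\M(X_1,T_1)=\M(X_2,T_2)$.
\end{enumerate}
Statements $(2)$ and $(3)$ are always equivalent. If the recurrent points of $T_1$ form an $F_\sigma$ set, then all three are equivalent.
\end{main}

The $F_\sigma$ condition holds for unions of minimal sets, so Theorem~\ref{GPS} is a special case; we do not use it in the proof. The condition also holds for systems with finitely many closed invariant sets. Thus the classification problem is settled for aperiodic systems of finite rank, among them the stationary Bratteli--Vershik systems of \cite{BKM,BKMS}. The condition fails for the product of a full shift and an odometer. We do not know whether $(3)$ implies $(1)$ without it, and we do not treat homeomorphisms with periodic points.

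The method comes from Ash's work on topological speedups \cite{Ash}; see also \cite{AO}. To place one minimal system inside the orbits of another, Ash copies a refining sequence of towers. He joins the copied levels using a key lemma, adapted from Glasner and Weiss \cite{GW}, which matches clopen sets of equal measure while the unmatched parts shrink to points. Without minimality a single point cannot take up the discrepancy between two sets. Our key lemma, Lemma~\ref{key}, distributes it over a closed set instead. We then copy towers so economically that the copied orbits fill the ambient ones outside a thin set.

The thin set is removed by an absorption theorem. For minimal relations such theorems are due to Giordano, Matui, Putnam, and Skau \cite{GPS2,GMPS1,Matui2}; see also \cite{Mel}. We follow their scheme of splitting off infinitely many copies of the defect and shifting them, in a form close to that of Melleray and Robert \cite{MR}. Our version, Theorem~\ref{absorb}, allows non-minimal relations and $\sigma$-compact defects, and has no \'etale hypothesis.

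Section $2$ collects facts about towers and measures. In Section $3$ we prove the main theorem for AF relations. In Section $4$ we show that the orbit relation of every aperiodic system is AF, which completes the proof. Section $5$ gives two applications.

\section{Preliminaries}
\subsection{Towers and AF relations}
Throughout, $X$ is a compact zero-dimensional metric space; isolated points do no harm. For an equivalence relation $R$ we write $[A]_R$, or $[A]$, for the saturation of a set $A$. For a homeomorphism $F$ we write $F(R)$ for $(F\times F)(R)$. A point is \emph{recurrent} if it is not isolated in its class.

\begin{definition}
A \emph{\textbf{tower partition}} is a finite partition $\cP$ of $X$ into clopen \emph{levels}, grouped into \emph{columns} $(P_1,\dots,P_r)$, together with homeomorphisms $\ell_j:P_1\to P_j$ in each column, where $\ell_1=\mathrm{id}$. The maps $\ell_j\ell_i^{-1}$ are the \emph{level maps}, and the union of their graphs is a \emph{\textbf{tower relation}}. An \emph{\textbf{AF relation}} $R$ is the union of an increasing sequence of tower relations $R_n$, its \emph{\textbf{stages}}.
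\end{definition}

The stages are fixed along with $R$, and $R_0$ is equality. A map is \emph{bounded} on a set if its graph over that set lies in one stage. The restriction of an AF relation to a clopen set is AF, with the restricted stages. The \emph{base} $B$ of a tower partition is the union of the first levels, and $\pi:X\to B$ denotes the projection along the level maps. A homeomorphism of $B$ which preserves each first level has a unique \emph{lift} to $X$ which preserves all levels and commutes with the level maps.

By subdividing the first levels we may make a tower partition finer than any given clopen partition, without changing its relation. Suppose that $\cP,\cP'$ have relations $K\subseteq K'$. Each level map of $\cP$ agrees locally with one of $\cP'$, because a $K'$-class meets a level of $\cP'$ at most once. Hence, after subdivision, $\cP'$ refines $\cP$ and $K$ is a union of graphs of level maps of $\cP'$. We then say that $\cP'$ \emph{extends} $\cP$.

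We will often choose points or permutations in each class of a stage. It is understood that the columns are first subdivided according to the finitely many clopen sets and smaller tower relations involved, and that the same choice is made throughout each column. Such choices produce clopen sets and bounded homeomorphisms.

\begin{lemma}\label{limit}
Let $\cP_n$ be tower partitions, each extending the last, with relations $K_n$. Let $F_n$ be homeomorphisms with $F_{n+1}(K_n)=F_n(K_n)$ and $F_{n+1}(P)=F_n(P)$ for $P\in\cP_n$. If the meshes of $\cP_n$ and $F_n\cP_n$ tend to $0$, then $F_n$ converges to a homeomorphism $F$ with $F(K_n)=F_n(K_n)$ and $F(P)=F_n(P)$ for $P\in\cP_n$.
\end{lemma}
\begin{proof}
The map $F_m^{-1}F_{m+1}$ preserves the levels of $\cP_m$ and commutes with its level maps. It therefore does the same for $\cP_n$ when $n\le m$. Thus $F_m(P)=F_n(P)$ and $F_m(K_n)=F_n(K_n)$ for $m\ge n$ and $P\in\cP_n$. The sequences $F_m$ and $F_m^{-1}$ are uniformly Cauchy, and these equalities of closed sets pass to the limit.
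\end{proof}

\subsection{Invariant measures and thin sets}
Let $R$ be an AF relation or the orbit relation of a homeomorphism. A measure is \emph{invariant} if it is preserved by every Borel injection with graph in $R$. It suffices to check this on the level maps, or on the homeomorphism. Let $\M(R)$ be the set of invariant Radon measures $\mu$ on open invariant sets $W_\mu$, where the zero measure and the empty set are allowed. We put $\mu(A)=\infty$ if $A\not\subseteq W_\mu$. With this convention $\M(R)$ is the set of all outer regular invariant Borel measures on $X$, and each is determined by its values on clopen sets. Thin sets are defined as in the introduction. Countable unions and saturations of thin sets are thin.

\begin{definition}
A homeomorphism $g:A\to B$ of clopen sets is \emph{\textbf{measure preserving}} if it preserves every $\mu\in\M(R)$. We write $A\cong B$ if such a $g$ exists.
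\end{definition}

Testing against the zero measure on an open invariant set $W$ shows that $x\in W$ if and only if $gx\in W$. So the classes of $x$ and $gx$ have the same closure, and $[A]=[B]$. If the maps $F_n$ in Lemma~\ref{limit} are measure preserving, then so is $F$.

\begin{lemma}\label{count}
Let $R$ be AF, let $U$ be clopen, and let $\eps>0$.
\begin{enumerate}[(a)]
\item Let $c_n$ be an $R_{m_n}$-class meeting $U$, where $m_n\to\infty$. Every weak$^*$ limit point of the uniform probability measures on $c_n\cap U$ is the restriction to $U$ of a member of $\M(R)$.
\item If $A\cong B$ are clopen subsets of $[U]$, then $\bigl||c\cap A|-|c\cap B|\bigr|\le\eps|c\cap U|$ for all classes $c$ of all sufficiently late stages.
\item A compact thin set $D\subseteq[U]$ has a clopen neighborhood $V$ such that $|c\cap V|\le\eps|c\cap U|$ for all classes $c$ of all sufficiently late stages.
\item Every point of a thin set is recurrent. A compact set of recurrent points which meets each class at most once is thin.
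\end{enumerate}
\end{lemma}
\begin{proof}
(a) A limit point $\nu$ is invariant for $R|U$. Write $[U]$ as a countable disjoint union of clopen sets, each sent into $U$ by a level map. Pulling back $\nu$ gives an invariant Radon measure on $[U]$ extending $\nu$.

(b) Otherwise apply (a) to $U\cup A\cup B$ and a sequence of offending classes. The resulting $\mu$ gives this set measure $1$, so $\mu(U)>0$. But then $|\mu(A)-\mu(B)|\ge\eps\mu(U)>0$.

(c) Let the clopen sets $V_n\subseteq[U]$ decrease to $D$. If for some $n$ the inequality holds for $V_n$ and all $R_n$-classes, then it holds at all later stages by addition. Otherwise apply (a) to $U\cup V_1$ and offending classes. We get $\mu(V_k)\ge\eps\mu(U)>0$ for all $k$, with $\mu(V_1)\le1$. So $D$ is not thin.

(d) If the class of $x$ meets a clopen set only in $x$, then (a) gives $\mu$ with $\mu(\{x\})=1$. Now let $D$ be as in the second claim, and let $O$ be clopen with $\mu(O)<\infty$. Enumerating the infinite sets $[x]\cap O$, for $x\in D\cap O$, gives infinitely many Borel injections $D\cap O\to O$ with graphs in $R$ and disjoint images. Hence $\mu(D\cap O)=0$.
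\end{proof}

Conversely, suppose that clopen sets satisfy $|c\cap V|\le\eps|c\cap U|$ for all classes of some stage. Summing over columns gives $\mu(V)\le\eps\mu(U)$ for all $\mu\in\M(R)$.

\section{Orbit Equivalence of AF Relations}
Here is the main theorem in the setting where we will prove it.

\begin{theorem}\label{AF}
Let $R'$ and $R$ be AF relations on $X'$ and $X$. Consider the statements that there is a homeomorphism $F:X'\to X$ such that, respectively,
\begin{enumerate}
\item $F(R')=R$;
\item the set $D=\{x:F([x]_{R'})\ne[Fx]_R\}$ and its image $F(D)$ are thin;
\item $F_*\M(R')=\M(R)$.
\end{enumerate}
Then $(2)$ and $(3)$ are equivalent. If the recurrent points of $R$ form an $F_\sigma$ set, all three are equivalent. The homeomorphisms obtained from $(3)$ act on $\M(R')$ in the same way as the given one.
\end{theorem}

That $(1)$ implies $(2)$ is trivial. In the other implications we use the given homeomorphism to identify $X'$ with $X$.

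\subsection{Proof of $(2)$ implies $(3)$}
The set $D$ is invariant and thin for both relations. Let $Z$ be closed and $R$-invariant. If a clopen set $U$ meets $Z$, then Lemma~\ref{count}(a) gives $\mu\in\M(R)$ with $\mu(U\cap Z)=\mu(U)=1$. Hence $Z\setminus D$ is dense in $Z$. The level maps of $R'$ send points of $Z\setminus D$ into $Z$, so by continuity $Z$ is $R'$-invariant.

Thus for each $\mu\in\M(R)$ the set $W_\mu$ is $R'$-invariant. On it the two relations agree outside a null set which is invariant for both. So $\mu\in\M(R')$, and the reverse inclusion follows by symmetry.\qed

\subsection{Proof of $(3)$ implies $(2)$}
We prove a little more than is needed, for use in the next subsection. Fix an $R$-invariant set $\Omega$ of recurrent points which is an increasing union of compact sets $\Omega_k$. The choice $\Omega=\emptyset$ is allowed.

\begin{definition}
Let $\cP$ be a finite clopen partition. A Borel set $E$ is \emph{\textbf{$(\cP,\eps)$-small}} if $E\cap\Omega$ is closed in $\Omega$ and
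$$\mu(E\cap P)\le\eps\mu(P)\qquad\text{for all }\mu\in\M(R),\ P\in\cP.$$
A homeomorphism between clopen sets is \emph{\textbf{nearly bounded}} if its graph lies in $R$ and, for all $\cP$ and $\eps>0$, it is bounded outside some $(\cP,\eps)$-small set.
\end{definition}

Smallness passes to coarser partitions, and the constants add under finite unions. A homeomorphism with graph in $R$ takes a small set to a set that is small for the image partition. Consequently, nearly bounded maps are closed under restriction to clopen sets, inversion, composition, and finite gluing.

The following is our version of the key lemma of \cite{Ash,GW}.

\begin{lemma}\label{key}
If $U\cong V$, then there is a nearly bounded homeomorphism $\varphi:U\to V$. If also $[U\cap V]=[U]$, then given $\cP$ and $\eps$ we may take $\varphi$ to be the identity on $U\cap V$ outside a $(\cP,\eps)$-small set.
\end{lemma}
\begin{proof}
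Since $[U]=[V]$, by compactness there is a stage in which every class meets both sets or neither. Permuting within these classes gives a bounded homeomorphism $\beta$ with $[\beta U\cap V]=[\beta U]$. So it is enough to prove the second statement. We may assume $\eps<1$.

For $f\in C(X,\Z)$ and a finite set $c$, let $f(c)$ be the sum of $f$ over $c$. For clopen $O$, let $H(O)$ be the group generated by the functions $\one_A-\one_B$, where $A\cong B$ are clopen subsets of $[O]$. It has three properties.
\begin{enumerate}[(i)]
\item $H(O_1\cup\dots\cup O_r)=H(O_1)+\dots+H(O_r)$. Indeed, split $A$ into clopen pieces lying in the sets $[O_j]$, and split $B$ correspondingly.
\item If $f\in H(O)$ and $\delta>0$, then $|f(c)|\le\delta|c\cap O|$ for the classes of all late stages. This is Lemma~\ref{count}(b).
\item If $f$ is supported in $[O]$ and $f(c)=0$ for all classes of some stage, then $f\in H(O)$. Indeed, $f$ is an integer combination of differences of levels in its support which lie in a common column.
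\end{enumerate}
Call a pair $(U',V')$ of clopen sets \emph{balanced} if $\one_{U'}-\one_{V'}\in H(U'\cap V')$. The pair $(U,V)$ is balanced, and it forms generation $0$. Choose successively finer clopen partitions $\cP_k$, $k\ge1$, which refine $\cP$ and have mesh tending to $0$.

At step $k\ge1$ do the following for each pair $(U',V')$ of generation $k-1$. Let $O_1,O_2,\dots$ be the nonempty intersections of $U'\cap V'$ with members of $\cP_k$. By (i), write $\one_{U'}-\one_{V'}=\sum_jf_j$ with $f_j\in H(O_j)$. Choose a stage whose classes $c$ satisfy
\begin{equation}\label{room}
|f_j(c)|\le\eps2^{-k}|c\cap O_j|,\qquad |c\cap O_j|\ge k\ \text{ if $c$ meets }O_j\cap\Omega_k.
\end{equation}
This is possible by (ii), and because $O_j\cap\Omega_k$ is a compact set of recurrent points.

We form disjoint clopen sets $A_j,B_j,C_j\subseteq O_j$. From each class $c$ meeting $O_j$, put one point in $C_j$. Put $|f_j(c)|$ further points in $A_j$ if $f_j(c)>0$, and in $B_j$ if $f_j(c)<0$. Let
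$$U_j=A_j\cup C_j,\qquad V_j=B_j\cup C_j.$$
Since $[C_j]=[O_j]$, property (iii) shows that $(U_j,V_j)$ is balanced. These pairs go into generation $k$. The sets $U'\setminus\bigcup U_j$ and $V'\setminus\bigcup V_j$ have equally many points in each class $c$. Define $\varphi$ from the first onto the second to be a bounded homeomorphism fixing their intersection pointwise.

Let $G_k$ be the union of all the sets $A_j\cup B_j$ of step $k$, and let $\Sigma_k$ be the union of all its sets $C_j$. Then $G_{k+1}\cup\Sigma_{k+1}\subseteq\Sigma_k$. With $\Sigma=\bigcap\Sigma_k$, we have defined a continuous bijection $\varphi:U\setminus\Sigma\to V\setminus\Sigma$. Extend it by the identity on $\Sigma$. On the neighborhood $\Sigma_k$ of $\Sigma$ it moves points by at most the mesh of $\cP_k$. So $\varphi$ is continuous, and hence is a homeomorphism with graph in $R$.

By \eqref{room}, for $P\in\cP_k$ and $\mu\in\M(R)$ we have
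$$\mu(G_k\cap P)\le\eps2^{-k}\mu(P),\qquad\mu(\Sigma_k\cap\Omega_k\cap P)\le\mu(P)/k.$$
The second inequality shows that $\Sigma\cap\Omega$ is thin. As $\Sigma\cup\bigcup_{k\ge l}G_k$ is closed, the set
$$E_l=(\Sigma\cap\Omega)\cup\bigcup_{k\ge l}G_k$$
is $(\cP_l,\eps2^{1-l})$-small. The points moved at step $k$ lie in $G_{k-1}\cup G_k$, where $G_0=U\setminus V$. Therefore $\varphi$ is bounded outside each $E_l$ and is the identity on $(U\cap V)\setminus E_1$.
\end{proof}

We use the key lemma to copy a stage of $R'$ into $R$ so that the copy contains most of a prescribed stage of $R$.

\begin{lemma}\label{step}
Suppose $\M(R')=\M(R)$. Let $L$ be a stage of $R$, let $\cP$ be a clopen partition, and let $\eps>0$. For all large $m$ there are a measure preserving homeomorphism $\theta$ of $X$ and a $(\cP,\eps)$-small set $E$ such that
\begin{enumerate}[(a)]
\item $\theta(P)=P$ for all $P\in\cP$;
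\item the level maps of $K=\theta(R'_m)$ are nearly bounded, so that $K\subseteq R$;
\item $[x]_L\subseteq[x]_K$ for all $x\notin E$.
\end{enumerate}
\end{lemma}
\begin{proof}
After refining, assume that $\cP$ is a tower partition of $L$, with heights at most $h$. Take $0<\delta<\min\{1/2,\eps/(2h)\}$. Apply Lemma~\ref{count}(b) to $R'$. For large $m$, every $R'_m$-class $c$ satisfies
$$\bigl||c\cap P|-|c\cap P'|\bigr|\le\delta|c\cap P|$$
whenever $P,P'$ lie in one column of $\cP$. Let $\cQ$ be a tower partition of $R'_m$ which refines $\cP$ as a partition.

Fix a column $(P_1,\dots,P_r)$ of $\cP$, with maps $\ell_j$. A \emph{string} is a tuple $(Q_1,\dots,Q_r)$ of levels from one column of $\cQ$ with $Q_j\subseteq P_j$. Select a maximal family of disjoint strings, and let $N_j$ be the union of their $j$th entries. Then $\mu(P_j\setminus N_j)\le\delta\mu(P_j)$ for all $\mu$. The set $U_j=\ell_j(N_1)$ satisfies the same estimate, and $U_j\cong N_j$.

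Moreover $[U_j\cap N_j]=[P_j]$. Otherwise Lemma~\ref{count}(a) would give $\mu$ with $\mu(P_j)=1$ and $\mu(U_j\cap N_j)=0$, contrary to $2\delta<1$. So Lemma~\ref{key} gives a nearly bounded $\psi_j:U_j\to N_j$ which is the identity on $U_j\cap N_j$ outside a $(\cP,\delta)$-small set $E_j\subseteq P_j$. We take $\psi_1=\mathrm{id}$.

In each selected string, replace $Q_j$ by $\widetilde Q_j=\psi_j\ell_j(Q_1)$. These sets again partition $N_j$. Do this for all columns of $\cP$, and put $\widetilde Q=Q$ for unselected levels. In every case $\widetilde Q\cong Q$, and the two sets lie in the same member of $\cP$.

Group the sets $\widetilde Q$ into columns as in $\cQ$. Within a string, join them by the maps $\psi_j\ell_j$. In each column, use Lemma~\ref{key} to join the first entries of the strings and the unselected levels to a fixed one among them. This yields a tower relation $K$ with nearly bounded level maps. On one level $Q$ of each column of $\cQ$ let $\theta:Q\to\widetilde Q$ be measure preserving, and extend $\theta$ so that it intertwines the level maps. Then (a) and (b) hold.

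Let $E$ be the $L$-saturation of the union of all the sets $(P_j\setminus N_j)\cup E_j$. It is $(\cP,2h\delta)$-small. An $L$-class outside $E$ has the form $\{\ell_jx\}_j$ with $x\in N_1$ and $\psi_j\ell_jx=\ell_jx$ for all $j$. This proves (c).
\end{proof}

The next proposition finishes the proof that $(3)$ implies $(2)$.

\begin{proposition}\label{copy}
Suppose $\M(R')=\M(R)$. There are a measure preserving homeomorphism $F$ and a thin set $D$, with $D\cap\Omega$ $\sigma$-compact, such that $S=F(R')$ satisfies $S\subseteq R$ and $R\setminus S\subseteq D\times D$.
\end{proposition}
\begin{proof}
We construct measure preserving homeomorphisms $F_n$, increasing integers $m_n$, and tower partitions $\cP_n$ of $K_n=F_n(R'_{m_n})$ with nearly bounded level maps. Begin with $F_0=\mathrm{id}$, $m_0=0$, and $\cP_0=\{X\}$.

Given these at step $n$, let $\pi:X\to B$ be the projection to the base of $\cP_n$. Outside some $(\cP_n,2^{-n})$-small set $N$, the graph of $\pi$ lies in a stage $L\supseteq R_n$. Both $R$ and $F_n(R')$ contain $K_n$. An invariant measure for the restriction of either one to $B$ therefore extends, by the level maps, to a member of $\M(R)$. So the two restrictions have the same invariant measures.

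Apply Lemma~\ref{step} on $B$ to these restrictions, using $\Omega\cap B$, the stage $L|B$, the partition into first levels, and $\eps=2^{-n}$. We obtain $m_{n+1}>m_n$, $\theta$, and $E$. Lift $\theta$ to $X$ and put $F_{n+1}=\theta F_n$. Then $K_{n+1}$ is the pullback by $\pi$ of the relation $K$ of the lemma, so its level maps are nearly bounded. Choose $\cP_{n+1}$ extending $\cP_n$ such that $\cP_{n+1}$ and $F_{n+1}^{-1}\cP_{n+1}$ have mesh less than $2^{-n}$. The set $E_n=N\cup\pi^{-1}E$ is $(\cP_n,2^{1-n})$-small, and
\begin{equation}\label{capture}
(x,y)\in R_n\ \text{ and }\ x,y\notin E_n\quad\Longrightarrow\quad(x,y)\in K_{n+1},
\end{equation}
since in that case $(\pi x,\pi y)\in L$ and $\pi x\notin E$.

Lemma~\ref{limit}, applied to the partitions $F_n^{-1}\cP_n$, gives a measure preserving $F$ with $S=F(R')=\bigcup K_n\subseteq R$. Put
$$D_k=\bigcap_{n\ge k}[E_n]_{R_k},\qquad D=\bigcup_kD_k.$$
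By \eqref{capture}, $R_k\setminus S\subseteq D_k\times D_k$. Each $D_k\cap\Omega$ is closed in $\Omega$, so $D\cap\Omega$ is $\sigma$-compact.

Finally, let $U$ be clopen with $\mu(U)<\infty$, and let $h$ bound the size of the $R_k$-classes. The clopen set $U'=[U]_{R_k}$ has finite measure and is a union of levels of $\cP_n$ for large $n$. For such $n$,
$$\mu(D_k\cap U)\le h\,\mu(E_n\cap U')\le h\,2^{1-n}\mu(U').$$
Hence $D$ is thin.
\end{proof}

\subsection{Proof of $(3)$ implies $(1)$}
It remains to absorb the set $D$. This takes three lemmas, which allow us to move a thin set, to split the classes passing through it, and to permute the resulting pieces.

\begin{lemma}\label{move}
Let $S$ be AF and let $D,D'$ be $\sigma$-compact thin sets. There is a measure preserving homeomorphism $\alpha$ with $\alpha(S)=S$ and $\alpha(D)\cap D'=\emptyset$.
\end{lemma}
\begin{proof}
Write $D\times D'=\bigcup_nC_n\times C'_n$ with compact factors. We construct bounded homeomorphisms $\alpha_n$, starting with the identity, and tower partitions $\cP_n$ of stages $S_{m_n}$ containing the graph of $\alpha_n$.

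Given these, let $P$ be a first level of $\cP_n$. The set $P\cap\pi(C_n\cup\alpha_n^{-1}C'_n)$ is compact and thin. By Lemma~\ref{count}(c), it has a clopen neighborhood $V\subseteq P$ which occupies at most half of $c\cap P$ for each class $c$ of some stage. So some bounded homeomorphism of $P$ moves $V$ off itself. Lift these maps to a homeomorphism $\theta$ of $X$ and put $\alpha_{n+1}=\alpha_n\theta$. Then $\alpha_{n+1}(C_n)\cap C'_n=\emptyset$.

Choose a suitable $m_{n+1}>m_n$ and $\cP_{n+1}$ extending $\cP_n$. Take it so fine that it and its image under $\alpha_{n+1}$ have mesh less than $2^{-n}$, and that $\alpha_{n+1}(Q)$ misses $C'_n$ for every level $Q$ meeting $C_n$. The limit $\alpha$ from Lemma~\ref{limit} satisfies $\alpha(C_n)\cap C'_n=\emptyset$ and $\alpha(S_{m_n})=\alpha_n(S_{m_n})=S_{m_n}$ for all $n$.
\end{proof}

Let $Y$ be a disjoint union of compact spaces $Y_1,Y_2,\dots$, possibly empty. A map $p:Y\to X$ is \emph{admissible} for $S$ if its restriction to each $Y_k$ is continuous and injective with thin image. The next lemma plays the part of Matui's splitting theorem \cite{Matui2}.

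\begin{lemma}\label{split}
Let $p$ be admissible for the AF relation $S$. There are an AF relation $S^\circ\subseteq S$ and a map $s:Y\to X$, admissible for $S^\circ$, such that
\begin{enumerate}[(a)]
\item every $S$-class which misses $p(Y)$ is an $S^\circ$-class;
\item every $S^\circ$-class in $[p(Y)]_S$ contains $s(y)$ for exactly one $y$;
\item $[s(y)]_{S^\circ}$ is a dense subset of $[p(y)]_S$ for every $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
At step $n$ we define $s$ on $Y_n$ and choose a stage $L_n\supseteq S_n$. We also choose disjoint clopen neighborhoods $V_n^k$ of $s(Y_k)$ for $k\le n$, with union $V_n$, and a tower relation $K_n\subseteq L_n$, whose classes we call \emph{cells}. We maintain two conditions.
\begin{enumerate}[(A)]
\item An $L_n$-class which misses $V_n$ is a cell. In an $L_n$-class which meets $V_n$, every cell contains exactly one point of $V_n$, its \emph{center}.
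\item The clopen set $O_n=X\setminus[V_n]_{L_n}$ meets every $S$-class.
\end{enumerate}
At the start $L_0=K_0$ is equality and $V_0=\emptyset$.

\textbf{Choosing $s$ on $Y_{n+1}$.} Take a tower partition $\cP$ of $L_n$ with mesh less than $2^{-n}$, base $B$, and heights at most $h$. The set $O_n\cap B$ meets every $S$-class. By Lemma~\ref{count}(c), some bounded continuous injection sends a clopen neighborhood of $p(Y_{n+1})$ into $O_n\cap B$. Compose it with $p$ to define $s$ on $Y_{n+1}$. The set $Z=s(Y_1\cup\dots\cup Y_{n+1})$ is compact and thin for $S$.

\textbf{Choosing $L_{n+1}$ and $V_{n+1}$.} Apply Lemma~\ref{count}(c) with $\eps=1/(2h)$ to $\pi(Z)\cap P$ in each first level $P$. We get a stage $L_{n+1}\supseteq L_n\cup S_{n+1}$ with the following property, valid for every sufficiently small neighborhood $V$ of $Z$. If an $L_{n+1}$-class has $a$ of its $L_n$-classes in a given column of $\cP$, then these contain at most $a/2$ points of $V$, and at least $a/2$ of them miss $V$. So we can assign injectively to each $v\in V$ a \emph{spare}: an $L_n$-class in $[v]_{L_{n+1}}$ which lies in the column of $v$ and misses $V$.

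The set $[Z]_{L_{n+1}}$ is also compact and thin. By Lemma~\ref{count}(c) with $U=X$ and $\eps=1/2$, condition (B) holds at step $n+1$ for all sufficiently small $V$. Choose $V_{n+1}$ small enough for both purposes, with
$$V_{n+1}^k\subseteq V_n^k\quad(k\le n),\qquad V_{n+1}^{n+1}\subseteq O_n\cap B,$$
and with each $V_{n+1}^k$ within distance $2^{-n}$ of $s(Y_k)$.

\textbf{Choosing $K_{n+1}$.} An $L_{n+1}$-class which misses $V_{n+1}$ becomes one cell. In any other $L_{n+1}$-class, order the points and send each old cell to a point of $V_{n+1}$ in that class. The rule depends on the $L_n$-class $c$ containing the cell.
\begin{itemize}
\item If $c$ misses $V_{n+1}$, all its cells go to one point. This point is $v$ if $c$ is the spare of $v$, and is the first point of $V_{n+1}$ otherwise.
\item If $c$ meets $V_{n+1}$ but not $V_n$, it is a single cell containing one point of $V_{n+1}$. It goes to that point.
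\item If $c$ meets both sets, a cell with center $z$ goes to the first point of $V_{n+1}\cap[z]_{L_j}$, where $j\ge0$ is least such that this set is nonempty.
\end{itemize}
Merge the cells sent to the same point. The old cell of any $v\in V_{n+1}$ goes to $v$, so (A) holds.

\textbf{Verification.} Put $S^\circ=\bigcup K_n$. By (A), distinct points of $Y$ have $S^\circ$-inequivalent images under $s$. Let $c$ be an $L_n$-class. If it misses $V_n$, it is a cell. Otherwise the third rule shows that, so long as $c$ meets each of $V_n,\dots,V_l$, all $K_l$-cells meeting $c$ have their centers in $c$. There are two cases.

Suppose that $l+1$ is the first index after $n$ at which $c$ misses $V_{l+1}$. Then the rules treat all these centers alike, and $c$ lies in a single $K_{l+1}$-cell.

Suppose instead that $c$ meets $V_l$ for all $l\ge n$. For $k>n$ it misses $O_{k-1}$, and hence every $V_l^k$. The sets $V_l^k$ with $k\le n$ decrease to $s(Y_k)$, and $c$ is finite. So eventually $c\cap V_l\subseteq s(Y)$, and every point of $c$ is $S^\circ$-equivalent to a point of $s(Y)$.

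The second case cannot occur in an $S$-class which misses $p(Y)$, and this proves (a). It does occur when $c$ meets $s(Y_1\cup\dots\cup Y_n)$, and this proves (b).

For large $n$ the $K_{n+1}$-cell of $s(y)$ contains the spare of $s(y)$. The spare omits $s(y)$ and has a point within $2^{-n}$ of each point of $[s(y)]_{L_n}$. This proves (c), and shows that $s(y)$ is recurrent for $S^\circ$. By Lemma~\ref{count}(d), each $s(Y_k)$ is thin for $S^\circ$.
\end{proof}

For minimal relations and compact $Y$, the next lemma follows from the pointed form of Krieger's theorem \cite{Krieger} proved in \cite{MR}; see also \cite{GPS2}.

\begin{lemma}\label{homog}
Let $s,t:Y\to X$ be admissible for an AF relation $S$, and suppose that each sends distinct points to inequivalent points. Assume that the classes of $s(y)$ and $t(y)$ have the same closure for every $y$. Then there is a measure preserving homeomorphism $\beta$ with $\beta(S)=S$ and $(\beta s(y),t(y))\in S$ for all $y$.
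\end{lemma}
\begin{proof}
Neither the hypotheses nor the conclusion change if, on each $Y_k$, we compose $s$ or $t$ piecewise with level maps. We construct bounded homeomorphisms $\beta_n$ and tower partitions $\cP_n$, with relations $K_n$ contained in stages of $S$, such that
\begin{equation}\label{same}
s(y)\text{ and }\beta_n^{-1}t(y)\text{ lie in the same level of }\cP_n\qquad(y\in Y_1\cup\dots\cup Y_n).
\end{equation}
Begin with $\beta_0=\mathrm{id}$ and $\cP_0=\{X\}$.

If $y\in Y_{n+1}$ and $s(y)\in P\in\cP_n$, then the class of $t(y)$ meets $\beta_n(P)$, because that of $s(y)$ does. By compactness we may alter $t$ on $Y_{n+1}$ so that \eqref{same} holds there too. On $Y_1\cup\dots\cup Y_{n+1}$ put $u=\pi s$ and $v=\pi\beta_n^{-1}t$. These are continuous injections into the base of $\cP_n$, with thin images.

Choose a stage $K_{n+1}\supseteq K_n\cup S_n$ and a tower partition $\cP_{n+1}$ of it which extends $\cP_n$ and has mesh less than $2^{-n}$. Fix a first level $P$ of $\cP_n$, and let $Q$ range over the levels of $\cP_{n+1}$ inside $P$. The sets $v(u^{-1}Q)\subseteq P\cap[Q]$ are compact, thin, and disjoint. By Lemma~\ref{count}(c), they have disjoint clopen neighborhoods $V_Q\subseteq P$ with $|c\cap V_Q|\le|c\cap Q|$ for all classes $c$ of some stage. Hence there is a bounded homeomorphism $\theta$ of $P$ with $\theta(Q)\supseteq V_Q$ for all $Q$. Do this for each $P$, lift $\theta$ to $X$, and put $\beta_{n+1}=\beta_n\theta$. Then \eqref{same} holds at step $n+1$.

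The situation is symmetric in $(s,\beta_n,\cP_n)$ and $(t,\beta_n^{-1},\beta_n\cP_n)$, and we perform the step alternately on the two sides. Both meshes then tend to $0$, and $\bigcup K_n=\bigcup\beta_n(K_n)=S$. The limit from Lemma~\ref{limit} satisfies $\beta(S)=S$, and $\beta s=t$ for the altered maps.
\end{proof}

\begin{theorem}[Absorption]\label{absorb}
Let $p,q:Y\to X$ be admissible for an AF relation $S$. Write $y\sim_py'$ if $(p(y),p(y'))\in S$, and define $\sim_q$ likewise. Suppose that $y\sim_py'$ implies $y\sim_qy'$, and that the classes of $p(y)$ and $q(y)$ always have the same closure. Let $R$ be the equivalence relation generated by $S$ and the pairs $(p(y),p(y'))$ with $y\sim_qy'$. Then $\beta(R)=S$ for some homeomorphism $\beta$ preserving every member of $\M(S)$.
\end{theorem}
\begin{proof}
The saturation of a $\sigma$-compact thin set is $\sigma$-compact and thin. So repeated use of Lemma~\ref{move} gives measure preserving automorphisms $\alpha_i$ of $S$, for $i\in\Z$, with $\alpha_0=\mathrm{id}$, such that the images of the maps
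$$p_i=\alpha_ip\quad(i\le0),\qquad p_i=\alpha_iq\quad(i>0)$$
have pairwise disjoint saturations. Apply Lemma~\ref{split} to the map $(i,y)\mapsto p_i(y)$ on $\Z\times Y$, obtaining $S^\circ$ and $s$. Let $c(i,y)$ be the $S^\circ$-class of $s(i,y)$. Every other $S^\circ$-class is a class of both $S$ and $R$.

Neither $S$ nor $R$ joins classes $c(i,y)$ with different values of $i$. For fixed $i$, the relation $S$ joins them according to $\sim_p$ if $i\le0$, and according to $\sim_q$ if $i\ge1$. The relation $R$ joins them according to $\sim_p$ if $i\le-1$, and according to $\sim_q$ if $i\ge0$.

The closure of $c(i,y)$ is the closure of $[p(y)]_S$, whatever the value of $i$. Lemma~\ref{homog} therefore gives an automorphism $\beta$ of $S^\circ$ which takes $c(i,y)$ onto $c(i+1,y)$ for all $i$ and $y$. It permutes the remaining $S^\circ$-classes, so $\beta(R)=S$. It preserves every member of $\M(S^\circ)\supseteq\M(S)$.
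\end{proof}

We can now finish the proof of Theorem~\ref{AF}.

\begin{proof}[Proof that $(3)$ implies $(1)$]
Let $\Omega$ be the set of all recurrent points of $R$, which is $\sigma$-compact by hypothesis. Take $F$, $S=F(R')$, and $D$ from Proposition~\ref{copy}. Then $S$ is AF and $\M(S)=\M(R)$. By Lemma~\ref{count}(d) we have $D\subseteq\Omega$, so $D$ is a union of compact thin sets $Y_k$. Let $p$ be the inclusion on each piece of their disjoint union $Y$.

Lemma~\ref{move}, applied to $R$, gives a measure preserving automorphism $\alpha$ of $R$ with $\alpha(D)\cap D=\emptyset$. Put $q=\alpha p$. As $\alpha$ preserves the members of $\M(S)$, the map $q$ is admissible for $S$, and the $S$-classes of $p(y)$ and $q(y)$ have the same closure. Since $R$ and $S$ agree outside $D$,
$$y\sim_qy'\iff(q(y),q(y'))\in R\iff(p(y),p(y'))\in R.$$
Since $R\setminus S\subseteq D\times D$, the relation generated in Theorem~\ref{absorb} is exactly $R$. Hence $\beta^{-1}F$ is a measure preserving homeomorphism taking $R'$ onto $R$.
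\end{proof}

\section{Aperiodic Homeomorphisms}
A relation which is orbit equivalent to an AF relation is called \emph{affable}. With our definitions it is then itself AF. Minimal homeomorphisms are affable by \cite{GPS}, and we show that aperiodicity is enough. The idea of breaking orbits along a closed set is due to Putnam \cite{Putnam1}, and was used for aperiodic systems by Medynets \cite{Med1}. We need the points of this set to be recurrent in both directions.

\begin{theorem}\label{affable}
The orbit relation of every aperiodic Cantor system $(X,T)$ is AF.
\end{theorem}
\begin{proof}
We construct decreasing clopen sets $B_n$, each meeting every orbit, starting with $B_0=X$. Given $B_{n-1}$, let $O$ be the open set of its points $x$ for which $T^ix$ and $T^{-j}x$ are at distance less than $1/n$ from $x$ for some $i,j\ge1$. Every minimal set meets $B_{n-1}$, and does so in points of $O$. Every orbit closure contains a minimal set, so $O$ meets every orbit.

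By compactness there are clopen sets $A_1,\dots,A_r\subseteq O$ whose union meets every orbit. By aperiodicity we may assume that $A_i\cap T^jA_i=\emptyset$ for $1\le j\le n$. Go through these sets in order, keeping the points of $A_i$ which are not within $n$ steps of a point kept from an earlier set. Let $B_n$ be the resulting clopen set.

The compact set $Z=\bigcap B_n$ meets each orbit at most once, and its points are both forward and backward recurrent. Let $S_n$ be the equivalence relation generated by the pairs $(T^{-1}x,x)$ with $x\notin B_n$. Return times to $B_n$ are bounded, so this is the tower relation of the Kakutani--Rokhlin partition over $B_n$. The classes of the AF relation $S=\bigcup S_n$ are the orbits missing $Z$ and the half orbits
$$\{T^kz:k\ge0\},\qquad\{T^kz:k<0\}\qquad(z\in Z).$$
By recurrence, each half is dense in the whole orbit. In particular $z$ and $T^{-1}z$ are recurrent for $S$, and Lemma~\ref{count}(d) shows that $Z$ and $T^{-1}Z$ are thin for $S$.

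Let $Y$ consist of two copies of $Z$. Let $p$ be the inclusion on the first copy and $T^{-1}$ on the second, and let $q$ be the inclusion on both. Theorem~\ref{absorb} applies, and the relation it generates is the orbit relation of $T$. So this relation equals $\beta^{-1}(S)$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Theorem~\ref{affable}, both orbit relations are AF. Apply Theorem~\ref{AF}, taking $R$ to be the orbit relation of $T_1$ and $R'$ that of $T_2$, and pass to inverse homeomorphisms.
\end{proof}

A system has \emph{finite rank} if it has Kakutani--Rokhlin partitions of arbitrarily small mesh with a bounded number of columns.

\begin{corollary}\label{rank}
Statements $(1)$, $(2)$, and $(3)$ of the Main Theorem are equivalent if $(X_1,T_1)$ is a union of minimal sets, has finitely many closed invariant sets, or has finite rank.
\end{corollary}
\begin{proof}
In the first case every point is recurrent. In the second, the points with a given orbit closure form a locally closed set. A point is recurrent exactly when its orbit closure has no isolated point. So the recurrent points form a finite union of locally closed sets, which is $F_\sigma$.

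In the third case, suppose the partitions have at most $r$ columns. Finitely many distinct closed invariant sets meet distinct collections of levels in a sufficiently fine partition, and hence distinct collections of columns. So there are at most $2^r$ closed invariant sets.
\end{proof}

\section{Examples}
Our first application shows that the orbit equivalence in Theorem~\ref{GPS} can be chosen continuously in a parameter.

\begin{proposition}
Let $T_t$ and $T'_t$ be minimal homeomorphisms of a Cantor set $X$, depending continuously on a point $t$ of a Cantor set $C$. Suppose that for each $t$ they have the same invariant probability measures. Then there are orbit equivalences $F_t$ from $T_t$ to $T'_t$ which depend continuously on $t$.
\end{proposition}
\begin{proof}
Consider $T(t,x)=(t,T_tx)$ and $T'(t,x)=(t,T'_tx)$ on $C\times X$. For both maps, the open invariant sets are the sets $O\times X$ with $O$ open. A Radon measure on $O\times X$ is invariant exactly when almost all of its conditional probability measures on the fibers are. Hence $\M(C\times X,T)=\M(C\times X,T')$. Every point is recurrent, so Theorems~\ref{AF} and~\ref{affable} give a measure preserving orbit equivalence. It preserves each orbit closure $\{t\}\times X$, and its restrictions to these fibers are the maps $F_t$.
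\end{proof}

In the second application an infinite measure supplies a concrete invariant. The back-and-forth argument in the proof is of the kind used for good measures by Akin \cite{Akin} and Karpel \cite{Karpel}.

\begin{proposition}
For $i=1,2$, let $(X_i,T_i)$ be aperiodic, with exactly one closed invariant set $Z_i$ other than $\emptyset$ and $X_i$. Suppose that $W_i=X_i\setminus Z_i$ carries a nonzero invariant Radon measure $\mu_i$ which is unique up to scaling and is infinite. Let $G_i\subseteq\mathbb R$ be the group generated by its values on compact open sets. Then the systems are orbit equivalent if and only if $(Z_1,T_1)$ and $(Z_2,T_2)$ are orbit equivalent and $G_1=\lambda G_2$ for some $\lambda>0$.
\end{proposition}
\begin{proof}
The conditions are clearly necessary. Conversely, rescale so that $G_1=G_2=G$, and let $f:Z_1\to Z_2$ be an orbit equivalence. The members of $\M(X_i,T_i)$ with domain $X_i$ are the finite invariant measures, all carried by $Z_i$. Those with domain $W_i$ are the multiples of $\mu_i$. By Corollary~\ref{rank}, it suffices to extend $f$ to a homeomorphism carrying $\mu_1$ to $\mu_2$.

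We claim that if $O\subseteq W_i$ is open, $a\in G$, and $0<a<\mu_i(O)$, then $O$ contains a compact open set of measure $a$. We may assume that $O$ is compact. Write $a=\int g\,d\mu_i$, where $g\in C(X_i,\Z)$ is supported in $W_i$. By Theorem~\ref{affable}, Lemma~\ref{count}(a), and the uniqueness of $\mu_i$, we have $0\le g(c)\le|c\cap O|$ for all classes $c$ of a late stage. Selecting $g(c)$ points from each $c\cap O$ proves the claim. By alternately refining and matching partitions, it follows that compact open subsets of $W_1$ and $W_2$ of equal measure are related by a homeomorphism carrying $\mu_1$ to $\mu_2$.

The points all of whose neighborhoods meet $W_i$ in infinite measure form a nonempty closed invariant subset of $Z_i$. So they form all of $Z_i$. Partition each $W_i$ into a sequence of compact open sets with diameters tending to $0$. At step $n$, let $A$ be the unmatched part of the $n$th set in $W_1$. If $A$ is nonempty, let $z\in Z_1$ be a point nearest to it. Match $A$, by a homeomorphism as above, with an unmatched compact open set of equal measure within $1/n$ of $f(z)$. Then do the same from the other side, using $f^{-1}$.

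Together with $f$, these maps form a bijection $X_1\to X_2$ carrying $\mu_1$ to $\mu_2$. It is continuous on $W_1$. It is also continuous at points of $Z_1$, since the sets matched at step $n$ lie near points which correspond under $f$, at distances tending to $0$.
\end{proof}

\end{document}
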